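\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title[Commuting Cat Maps and QUE]{Commuting Cat Maps, Positive Entropy, and Quantum Unique Ergodicity}
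\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Quantum Unique Ergodicity for the joint eigenfunctions of two commuting quantum cat maps that generate a totally irreducible action of rank two, with no exceptional values of Planck's constant. Previously, at best half of the limiting mass was known to equidistribute. The result holds for joint $o(1/\log N)$-quasimodes, and this order is optimal. The proof establishes positive entropy on almost every ergodic component, by combining a kernel argument of Brooks and Lindenstrauss with the Subspace Theorem.

We also treat reducible actions of higher rank, and show that rational isotropic subspaces are the only obstruction to equidistribution.
\end{abstract}

\maketitle

\section{Introduction}

Rudnick and Sarnak \cite{RS} conjectured that on a compact negatively curved manifold, every sequence of Laplace eigenfunctions of growing energy equidistributes. This property is called Quantum Unique Ergodicity (QUE). Lindenstrauss and Sarnak raised the same question for locally symmetric spaces of higher rank (see \cite[\S1.2]{SV}), where several commuting operators quantize an action of $\R^r$. Such actions have very few invariant measures of positive entropy, and so a central difficulty is to exclude components of entropy zero. Without Hecke operators this has not been achieved in general, although Anantharaman and Silberman \cite{AS} found a Haar component in certain cases.

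The standard model for these questions is the quantum cat map of Hannay and Berry \cite{HB}, which quantizes a matrix $A\in\Sp(2d,\Z)$ with Planck's constant $1/N$. For $d=1$, QUE is false along a sparse sequence of $N$ \cite{FND}. It is restored by imposing a group of Hecke operators that grows with $N$, as shown by Kurlberg and Rudnick \cite{KR1} and, in higher dimension, by Kelmer \cite{Kel}. The model for the higher rank problem is instead a \emph{fixed} pair of commuting matrices. Rivi\`ere and Wolf \cite{RW} proved in the irreducible case that the limit measures then have a Lebesgue component, of weight at least $1/2$ for a suitable commuting group, and that the remainder has entropy zero. Whether this remainder can occur was left open.

Here we show that it cannot. We follow the approach of Brooks and Lindenstrauss \cite{BL}, who proved that on a compact congruence surface a single Hecke operator forces positive entropy on almost every ergodic component, and hence QUE by \cite{Lin}.

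We use the conventions of \cite[\S1]{Kel}. Write $e(t)=e^{2\pi it}$. Points of $\T^{2d}$ are columns, and frequencies $n=(n_1,n_2)\in\Z^d\times\Z^d$ are rows, with symplectic form $\omega(n,m)=n_1\cdot m_2-n_2\cdot m_1$. On $\cH_N=\ell^2((\Z/N\Z)^d)$ the unitary operators
$$T_N(n)\psi(y)=e\Big(\frac{n_1\cdot n_2}{2N}+\frac{n_2\cdot y}{N}\Big)\psi(y+n_1)$$
satisfy
\begin{equation}\label{weyl}
T_N(n)T_N(m)=e\Big(\frac{\omega(n,m)}{2N}\Big)T_N(n+m),
\end{equation}
and $f\in C^\infty(\T^{2d})$ is quantized by $\Op_N(f)=\sum_n\hat f(n)T_N(n)$. A \textbf{propagator} for $A\in\Sp(2d,\Z)$ is a unitary operator with
\begin{equation}\label{egorov}
U_N(A)^{-1}T_N(n)U_N(A)=T_N(nA)\qquad\text{for all }n\in\Z^{2d}.
\end{equation}
One exists for every $N$ if $A$ lies in the theta group (for instance if $A\equiv I \bmod 2$), and for every $A$ if $N$ is even. We let $N$ run over any levels at which our matrices have propagators. Given unit vectors $\psi_N\in\cH_N$ with $N\to\infty$, each limit point of the distributions $f\mapsto\langle\Op_N(f)\psi_N,\psi_N\rangle$ is a probability measure on $\T^{2d}$, called a \textbf{semiclassical measure}.

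Fix commuting matrices $A_1,\dots,A_h\in\Sp(2d,\Z)$, generating a group $\Lambda$. A unit vector $\psi\in\cH_N$ is a \textbf{joint $\varepsilon$-quasimode} if there are $z_i\in\C$ of modulus one with
$$\|U_N(A_i)\psi-z_i\psi\|\le\varepsilon\qquad(1\le i\le h).$$
We speak of a sequence of joint $o(1/\log N)$-quasimodes if $\psi_N$ is a joint $\varepsilon_N$-quasimode and $\varepsilon_N\log N\to0$. Joint eigenfunctions are the main example.

\begin{Definition}\label{higher rank}
The group $\Lambda$ is of \textbf{higher rank} if its elements are diagonalizable over $\C$ and, for every subgroup $\Lambda'$ of finite index and every nonzero $\Lambda'$-invariant subspace $W\subset\Q^{2d}$, the image of $\Lambda'$ in $\GL(W)$ has rank at least two.
\end{Definition}

A set of frequencies is \textbf{isotropic} if $\omega$ vanishes identically on it. If $L\subset\Z^{2d}$ is a $\Lambda'$-invariant subgroup, its Pontryagin dual $\widehat L$ is a quotient torus of $\T^{2d}$ on which $\Lambda'$ acts. Our main result is the following; the basic case is $\Lambda'=\Lambda$ and $L=\Z^{2d}$.

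\begin{Theorem}\label{main}
Let $\Lambda$ be of higher rank, and let $\mu$ be a semiclassical measure of a sequence of joint $o(1/\log N)$-quasimodes. Let $\Lambda'<\Lambda$ have finite index, and let $L\subset\Z^{2d}$ be a $\Lambda'$-invariant subgroup that is not isotropic. Then there is $g\in\Lambda'$ such that almost every $\Lambda'$-ergodic component of $\mu$ projects to a measure on $\widehat L$ of positive entropy under $g$.
\end{Theorem}

Combining this with the measure classification of Einsiedler and Lindenstrauss \cite{EL}, which was brought to this setting in \cite{RW}, we obtain QUE.

\begin{Corollary}\label{QUE}
Let $\Lambda$ be of higher rank, and suppose that no subgroup of finite index preserves a nonzero isotropic subspace of $\Q^{2d}$. Then every sequence of joint $o(1/\log N)$-quasimodes satisfies
$$\langle\Op_N(f)\psi_N,\psi_N\rangle\longrightarrow\int_{\T^{2d}}f(x)\,dx\qquad\text{for all }f\in C^\infty(\T^{2d}).$$
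In particular, this holds for the joint eigenfunctions of $U_N(A)$ and $U_N(B)$ whenever $A$ and $B$ commute and are multiplicatively independent, and every positive power of $A$ has characteristic polynomial irreducible over $\Q$.
\end{Corollary}

The last assertion covers all the matrices in \cite[Theorem 1.1]{RW}. It replaces the weight $1/2-\varepsilon$, obtained there for a specially chosen $B$, by the weight $1$ for every $B$. A matrix $B$ of this kind exists, for example, whenever $A$ is as in the corollary, hyperbolic, and $d\ge3$ (see \cite[\S1.2]{RW}). For such $A$, the whole Hecke group in Kelmer's theorem can therefore be replaced by one fixed matrix.

For a single matrix less is known. Under suitable irreducibility assumptions, all eigenfunctions equidistribute along a set of $N$ of density one \cite{KR2,KORS}, and all semiclassical measures have full support \cite{DJ,Kim}. The equidistribution results of \cite{KR1,KR2,Kel,KORS} average over a group whose order modulo $N$ is at least a power of $N$. No such bound is available for $\Lambda$ at every $N$, and we use only words of length $O(\log N)$. This is why quasimodes are allowed, and their order cannot be relaxed.

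\begin{Proposition}\label{sharp}
Suppose that the $U_N(A_i)$ commute. For every $\epsilon>0$ there is a sequence of joint $(\epsilon/\log N)$-quasimodes all of whose semiclassical measures have an atom at the origin.
\end{Proposition}

Commutativity of the propagators can be arranged by passing to a subgroup of finite index \cite[\S1]{Kel}, \cite[\S2.2]{RW}. The hypothesis on isotropic subspaces is necessary as well, and we can say what happens without it.

\begin{Theorem}\label{reducible}
Let $\Lambda$ be of higher rank, and let $\mathcal V$ be the set of isotropic subspaces of $\Q^{2d}$ that are preserved by some subgroup of finite index.
\begin{enumerate}
\item Let $\mu$ be a semiclassical measure of joint $o(1/\log N)$-quasimodes. Almost every $\Lambda$-ergodic component of $\mu$ is a finite average of probability measures, each with Fourier transform supported in some $V\in\mathcal V$.
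\item If $\mathcal V$ contains a nonzero subspace and the $U_N(A_i)$ commute, then some sequence of joint eigenfunctions does not equidistribute.
\end{enumerate}
\end{Theorem}

Part (2) is a variant of Kelmer's construction of scars \cite{Kel}. Proposition~\ref{sharp} adapts the constructions of \cite{FND,Br2}.

Let us describe the proof of Theorem~\ref{main}. A component of entropy zero places mass on a very small set $S$. The idea of \cite{BL} is to test such a set against a kernel of Fej\'er type. The kernel is bounded below, so it detects any positive amount of mass. It also has small coefficients, and few of the Hecke translates that it involves return to the set. We have no Hecke tree, but the failure of commutativity at long times supplies a substitute: observables evolved to time $v_j\in\Z^2$ act as \emph{translations} on observables evolved to time $v_i$. The translations are the multiples of one point $y_{ij}$, which is the image at time $v_i-v_j$ of a point at distance about $1/N$ from the origin. Unless $y_{ij}$ is close to a torsion point of small order, the kernel argument shows that lying in $S$ at time $v_i$ and lying in $S$ at time $v_j$ are almost orthogonal conditions. With $k$ such times, $S$ has small mass. A comparison of two times is what underlies the bounds of $1/2$ in \cite{FN,Br1}. Commutation phases were also used to constrain invariant states of noncommutative tori in \cite{NT}.

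The main new step is to find $k$ times, for arbitrarily large $k$, all of whose differences are admissible. In Section~\ref{returns} we use the Subspace Theorem to show that close returns to the origin are sparse at every large scale, and then choose the times by a nested construction in the spirit of \cite{Sch}. Our use of the Subspace Theorem develops that of Bugeaud, Corvaja and Zannier \cite{BCZ}, and of Corvaja, Rudnick and Zannier \cite{CRZ}, who bounded the periods of matrices modulo $N$ from below. Some input of this kind is unavoidable. If $A^P\equiv B^P\equiv I \bmod 2N$ held with $P=O(\log N)$ for infinitely many $N$, then for small $\epsilon$ the scarred quasimodes that we construct for Proposition~\ref{sharp} would be exact eigenfunctions.

The argument gives no rate of convergence. It relies on the exact relations \eqref{weyl} and \eqref{egorov}, and we make no claim about locally symmetric spaces, or about the eigenfunctions of a single matrix.

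\section{Semiclassical Measures of Quasimodes}\label{measures}

\subsection{Passing to the Limit}\label{limit}

Let $\mu$ be a semiclassical measure of a sequence of unit vectors $\psi_N$. Pass to a subsequence along which $\mu$ is the limit, and fix a nonprincipal ultrafilter $\cU$ on it. Let $\cH$ be the ultraproduct of the $\cH_N$. This is the Hilbert space of bounded sequences modulo null sequences, with inner product $\lim_\cU\langle\cdot,\cdot\rangle$. The $\psi_N$ define a unit vector $\psi\in\cH$, and a sequence of unitary operators defines a unitary operator on $\cH$.

For any sequence $g_N\in\Sp(2d,\Z)$, put
\begin{equation}\label{tau}
\tau(n)=\big(T_N(ng_N)\big)_N\qquad(n\in\Z^{2d}).
\end{equation}
Since $\omega(ng_N,mg_N)/2N=\omega(n,m)/2N\to0$, this is a unitary representation of $\Z^{2d}$ by \eqref{weyl}. Hence $\tau(n)=\int e(nx)\,dE(x)$ for a projection-valued measure $E$ on $\T^{2d}$. When all $g_N=I$, the scalar measure $\langle E(\cdot)\psi,\psi\rangle$ is $\mu$ by definition.

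\begin{Lemma}\label{same measure}
Suppose that the $\psi_N$ are joint $o(1/\log N)$-quasimodes, and that $g_N$ is a word of length $O(\log N)$ in the $A_i^{\pm1}$. Then $\langle E(\cdot)\psi,\psi\rangle=\mu$. In particular, $\mu$ is $\Lambda$-invariant.
\end{Lemma}

\begin{proof}
Let $U_N$ be the corresponding word in the propagators. The triangle inequality gives $\|U_N\psi_N-z_N\psi_N\|\to0$ for suitable $|z_N|=1$. By \eqref{egorov},
$$\langle T_N(ng_N)\psi_N,\psi_N\rangle=\langle T_N(n)U_N\psi_N,U_N\psi_N\rangle=\langle T_N(n)\psi_N,\psi_N\rangle+o(1).$$
So the two measures have the same Fourier coefficients. Constant sequences $g_N$ give the invariance.
\end{proof}

\subsection{Arithmetic Coordinates}\label{coordinates}

Let $\Lambda'$ and $L$ be as in Theorem~\ref{main}. Since $\Lambda'$ is abelian and diagonalizable, $L\otimes\Q$ is a sum of irreducible $\Lambda'$-invariant subspaces. Two of them, $W$ and $W'$, possibly equal, satisfy $\omega(W,W')\ne0$. By irreducibility, $\omega$ is a perfect pairing between them.

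The $\Q$-algebra generated by $\Lambda'$ in $\operatorname{End}(W)$ is a number field $K$, over which $W$ has dimension one. Let $D=[K:\Q]$, and let $\cO$ be the ring of integers. The image $u_g$ of $g\in\Lambda'$ is a unit of $\cO$. Choose a $\Q$-linear isomorphism $\iota:K\to W$ with $\iota(n)g=\iota(u_gn)$, and define $\iota':K\to W'$ by $\omega(\iota(n),\iota'(m))=\Tr(nm)$. Multiply both maps by positive integers so that they send $\cO$ into $L$. Since $g$ preserves $\omega$, we then have, for some integer $c\geq1$,
\begin{equation}\label{iota}
\begin{gathered}
\iota(n)g=\iota(u_gn),\qquad \iota'(m)g=\iota'(u_g^{-1}m),\\
\omega(\iota(n),\iota'(m))=c\Tr(nm).
\end{gathered}
\end{equation}

Let $\fa\supset\cO$ be the inverse different and $K_\R=K\otimes\R$. The pairing $e(\Tr(ny))$ identifies the dual of $\cO$ with the torus $Y=K_\R/\fa$. Dual to $\iota$ and $\iota'$ are homomorphisms $\pi,\pi':\T^{2d}\to Y$. They factor through $\widehat L$, and satisfy $\pi(gx)=u_g\pi(x)$ and $\pi'(gx)=u_g^{-1}\pi'(x)$.

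By Definition~\ref{higher rank} there are $g_1,g_2\in\Lambda'$ whose images $u_1,u_2$ are multiplicatively independent. For $v=(v',v'')\in\Z^2$ write $g^v=g_1^{v'}g_2^{v''}$ and $u^v=u_1^{v'}u_2^{v''}$. The letter $\sigma$ runs over the $D$ embeddings $K\to\C$, extended linearly to $K_\R$. Let $\lambda_\sigma$ be the linear form on $\R^2$ with $\lambda_\sigma(v)=\log|\sigma(u^v)|$ on $\Z^2$. Then $\lambda_{\bar\sigma}=\lambda_\sigma$ and $\sum_\sigma\lambda_\sigma=0$. By Dirichlet's unit theorem these forms have no common kernel, so
\begin{equation}\label{norm}
\|v\|=\sum_\sigma\max(\lambda_\sigma(v),0)=\frac12\sum_\sigma|\lambda_\sigma(v)|
\end{equation}
is a norm on $\R^2$. Until the end of Section~\ref{returns}, implied constants depend only on $K,u_1,u_2$ unless we indicate otherwise.

Call $\sigma$ \textbf{hyperbolic} if $\lambda_\sigma\ne0$. For $r\ge0$ put
$$\cB(r)=\{y\in K_\R:\ |\sigma(y)|\le r\text{ for hyperbolic }\sigma,\ \ |\sigma(y)|\le1\text{ for other }\sigma\}.$$
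Note that $\cB(r)\cB(r')\subset\cB(rr')$. We use the same notation for the images in $Y$ of these boxes and their dilates. If $\Lambda$ acts hyperbolically, one may think of $\cB(r)$ as a ball and of $\cB(0)$ as the origin. Finally, fix $\rho=1/(6D)$.

\subsection{Measures of Entropy Zero}

Call a Borel set $S\subset Y$ \textbf{thin} if, for every $R\ge1$, it can be covered by $O_S(R^{1/4})$ translates of $\rho\cB(R^{-D-1})$. A finite union of thin sets is thin. Fix $v_0\in\Z^2$ with $|\lambda_\sigma(v_0)|\ge1$ for all hyperbolic $\sigma$, and put $\alpha=u^{v_0}$.

\begin{Lemma}\label{thin}
Let $\nu$ be an $\alpha$-invariant probability measure on $Y$ of entropy zero. Then there is a thin set $S$ with $\nu(S)>3/4$.
\end{Lemma}

\begin{proof}
Choose $0<\rho'\le\rho$ so small that $(1+\max_\sigma|\sigma(\alpha)|)\rho'\cB(1)$ contains no nonzero point of $\fa$. Take a finite Borel partition $\mathcal P$ of $Y$ with $P-P\subset\rho'\cB(1)$ for all $P\in\mathcal P$. Suppose that $y,y'$ lie in one atom of $\mathcal P_n=\bigvee_{|i|\le n}\alpha^i\mathcal P$, and let $z_i\in\rho'\cB(1)$ represent $\alpha^i(y-y')$ for $|i|\le n$. Then $z_{i+1}-\alpha z_i$ lies in $\fa$, and vanishes by the choice of $\rho'$. Thus $z_{\pm n}=\alpha^{\pm n}z_0$, which gives $z_0\in\rho\cB(e^{-n})$. So each atom of $\mathcal P_n$ lies in a translate of $\rho\cB(e^{-n})$.

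Let $\eta=1/(8D+8)$. We apply the Shannon--McMillan--Breiman theorem to $\alpha$ and to $\alpha^{-1}$. The limit functions are nonnegative with integral zero, so they vanish almost everywhere, whether or not $\nu$ is ergodic. Hence there are $n_0$ and a Borel set $S$ with $\nu(S)>3/4$ such that, for $n\ge n_0$, every atom of $\bigvee_{i=0}^n\alpha^{i}\mathcal P$ or of $\bigvee_{i=0}^n\alpha^{-i}\mathcal P$ that meets $S$ has measure at least $e^{-\eta n}$. Then $S$ meets at most $e^{2\eta n}$ atoms of $\mathcal P_n$. Take $n=n_0+\lceil(D+1)\log R\rceil$.
\end{proof}

\section{The Orthogonality Lemma}\label{kernel}

The following statement is our version of the kernel argument of \cite{BL}.

\begin{Lemma}\label{orthogonality}
Let $R_0$ be sufficiently large in terms of $K$, and let $y\in Y$ satisfy
\begin{equation}\label{admissible}
my\notin\cB(0)\qquad\text{for all nonzero }m\in\cO\cap4\cB(R_0).
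\end{equation}
Let $\beta,\beta'$ be unitary representations of the additive group $\cO$ on one Hilbert space, with projection-valued measures $F,F'$ on $Y$, and suppose that
\begin{equation}\label{commutation}
\beta(n)\beta'(m)=e(\Tr(nmy))\,\beta'(m)\beta(n)\qquad(n,m\in\cO).
\end{equation}
Then for every thin set $S$ we have $\|F'(S)F(S)\|\lesssim_S R_0^{-1/8}$.
\end{Lemma}

\subsection{Choosing the Scale}

We first find a scale at which the multiples of $y$ are well separated.

\begin{Lemma}\label{scale}
If $R_0$ is sufficiently large and \eqref{admissible} holds, there is $R\ge R_0$ such that $my\notin\cB(R^{-D-1})$ for all nonzero $m\in\cO\cap4\cB(R)$.
\end{Lemma}

\begin{proof}
Suppose not, lift $y$ to $K_\R$, and put $R_t=2^tR_0$. For each $t\ge0$ there are $0\ne m_t\in\cO\cap4\cB(R_t)$ and $z_t\in\fa$ with $w_t=m_ty-z_t\in\cB(R_t^{-D-1})$. The element
$$m_{t+1}w_t-m_tw_{t+1}=m_tz_{t+1}-m_{t+1}z_t$$
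lies in $\fa\cap12\cB(R_t^{-D})$, so its norm has absolute value at most $(12/R_0)^D$. The norms of nonzero elements of $\fa$ are bounded away from zero, so this element vanishes if $R_0$ is large. Hence $w_t/m_t$ does not depend on $t$.

Since $|\Nm m_t|\ge1$, we have $|\sigma(m_t)|\ge(4R_t)^{1-D}$. For hyperbolic $\sigma$ it follows that $|\sigma(w_t/m_t)|\le4^DR_t^{-2}\to0$, and so $\sigma(w_0)=0$. Thus $w_0\in\cB(0)$, contrary to \eqref{admissible}.
\end{proof}

\subsection{Constructing the Kernel}

\begin{proof}[Proof of Lemma~\ref{orthogonality}]
Take $R$ from Lemma~\ref{scale}, and cover $S$ by the sets $y_l+\rho\cB(R^{-D-1})$, $1\le l\le\kappa$, where $\kappa\lesssim_SR^{1/4}$. Let $\cM=\cO\cap\cB(R)$. The box $\cB(R)$ is convex and symmetric, of volume $\gtrsim R$, so Minkowski's pigeonhole argument gives $|\cM|\gtrsim R$. Consider the sum of Fej\'er kernels
$$\Phi(z)=\frac4{|\cM|^2}\sum_{l=1}^\kappa\Big|\sum_{m\in\cM}e\big(\Tr(m(z-y_l))\big)\Big|^2=\sum_{m\in\cM-\cM}a_m\,e(\Tr(mz)).$$
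Its coefficients satisfy $|a_m|\le4\kappa/|\cM|$. If $z-y_l\in\rho\cB(R^{-D-1})$ and $m\in\cM$, then $|\Tr(m(z-y_l))|\le D\rho=1/6$, so every term of the corresponding inner sum has real part at least $1/2$. Therefore $\Phi\ge1_S$ on all of $Y$. Writing $P=F(S)$, we obtain
\begin{equation}\label{positivity}
0\le PF'(S)P\le\sum_{m\in\cM-\cM}a_m\,P\beta'(m)P.
\end{equation}

Few terms on the right are nonzero. By \eqref{commutation} and the uniqueness of spectral measures, $\beta'(m)^{-1}F(S)\beta'(m)=F(S-my)$. Hence
$$P\beta'(m)P=\beta'(m)F\big((S-my)\cap S\big),$$
which vanishes unless $my\in S-S$. The set $S-S$ is covered by $\kappa^2$ translates of $2\rho\cB(R^{-D-1})$. If $my$ and $m'y$ lie in the same translate, with $m,m'\in\cM-\cM$, then $m-m'\in4\cB(R)$ and $(m-m')y\in\cB(R^{-D-1})$. This forces $m=m'$ by the choice of $R$. So at most $\kappa^2$ terms survive in \eqref{positivity}, and
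\[\|F'(S)P\|^2=\|PF'(S)P\|\le\frac{4\kappa^3}{|\cM|}\lesssim_SR^{-1/4}\le R_0^{-1/4}.\qedhere\]
\end{proof}

\section{Close Returns to the Origin}\label{returns}

To verify \eqref{admissible} we must control the times at which a rational point of $Y$ comes close to the origin. Such a point is a coset $\cX\subset K$ of $\fa$, and we always assume that $0\notin\cX$. For $\zeta\in\cX$ define its set of \textbf{return times} and its \textbf{depth} by
$$H_\zeta=\{v\in\R^2:\ e^{\lambda_\sigma(v)}|\sigma(\zeta)|\le2\text{ for all }\sigma\},\qquad s(\zeta)=\log\frac{2^D}{|\Nm\zeta|}.$$
Put $\delta_\sigma(\zeta,v)=\log2-\lambda_\sigma(v)-\log|\sigma(\zeta)|$. For $v\in H_\zeta$ we have
\begin{equation}\label{depth}
\delta_\sigma(\zeta,v)\ge0,\qquad\sum_\sigma\delta_\sigma(\zeta,v)=s(\zeta).
\end{equation}
If $v,w\in H_\zeta$ then $\lambda_\sigma(v-w)\le\delta_\sigma(\zeta,w)$. Hence $H_\zeta$ has diameter at most $s(\zeta)$ in the norm \eqref{norm}. All squares below have sides parallel to the axes.

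\subsection{Counting the Returns}

The product formula allows about $M^2$ returns of depth $\ell$ in a square of side $M\ell$. We show that there are far fewer.

\begin{Proposition}\label{count}
For every $M\ge2$ there is $\ell_0(M)$ with the following property. Let $\ell\ge\ell_0(M)$, let $\cX$ be any coset as above, and let $Q$ be a square of side $M\ell$. Then
$$\#\{\zeta\in\cX:\ s(\zeta)\ge\ell,\ H_\zeta\cap Q\ne\emptyset\}\lesssim M\log M.$$
\end{Proposition}

We use Schmidt's Subspace Theorem in the following form; see \cite[\S7.2]{BG}.

\begin{Theorem}[Schmidt]\label{schmidt}
Let $r\ge2$ and $\epsilon>0$. For each $\sigma$ let $f_{\sigma,1},\dots,f_{\sigma,r}$ be linearly independent $K$-linear forms on $K^r$, with $f_{\bar\sigma,i}=f_{\sigma,i}$. Then the nonzero $x\in\cO^r$ with
$$\prod_\sigma\prod_{i=1}^r|\sigma(f_{\sigma,i}(x))|\le\Big(\max_{\sigma,i}|\sigma(x_i)|\Big)^{-\epsilon}$$
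lie in finitely many proper subspaces of $K^r$.
\end{Theorem}

Fix $M$ and an integer $n\geq2$. Suppose that there are numbers $\ell_t\to\infty$, cosets $\cX_t$, and squares $Q_t$ of side $M\ell_t$, for which the set in Proposition~\ref{count} has at least $Dn$ elements. It suffices to show that $n\lesssim M\log M$.

For $v\in\Z^2$ we have $H_{u^v\zeta}=H_\zeta-v$ and $s(u^v\zeta)=s(\zeta)$. After multiplying $\cX_t$ by a unit, we may therefore assume that $Q_t\subset[0,M\ell_t+1]^2$. By \eqref{depth} and the pigeonhole principle, there are an embedding $\sigma_0$, distinct $\zeta_{1,t},\dots,\zeta_{n,t}\in\cX_t$, and points $v_{i,t}\in H_{\zeta_{i,t}}\cap Q_t$ with $\delta_{\sigma_0}(\zeta_{i,t},v_{i,t})\ge\ell_t/D$. Pass to a subsequence along which $\sigma_0$ is constant and
$$v_{i,t}/\ell_t\longrightarrow p_i\in[0,M]^2.$$

Fix a nonprincipal ultrafilter on the indices $t$, and say that a property holds for \emph{most} $t$ if it holds on a set in the ultrafilter. Sequences in $K$, identified when they agree for most $t$, form a vector space over $K$. For such a sequence $w=(w_t)$ put
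$$o_\sigma(w)=\lim\frac{-\log|\sigma(w_t)|}{\ell_t},$$
the limit being taken along the ultrafilter. Then $o_\sigma(w+w')\ge\min(o_\sigma(w),o_\sigma(w'))$, and $o_\sigma$ is unchanged by multiplication by $K^\times$. Write $\zeta_i=(\zeta_{i,t})$, and set $\epsilon_{\sigma_0}=1/D$ and $\epsilon_\sigma=0$ for $\sigma\neq\sigma_0$. Our choices give $o_\sigma(\zeta_i)\ge\lambda_\sigma(p_i)+\epsilon_\sigma$, and so
\begin{equation}\label{differences}
o_\sigma(\zeta_i-\zeta_j)\ge\min\big(\lambda_\sigma(p_i),\lambda_\sigma(p_j)\big)+\epsilon_\sigma.
\end{equation}

Let $\cW$ be the $K$-span of the differences $\zeta_i-\zeta_j$. These differences have entries in $\fa$. Thus every $w\in\cW$ has a nonzero integer multiple with entries in $\cO$, and satisfies $o_\sigma(w)>-\infty$ for all $\sigma$.

\begin{Lemma}\label{bases}
Let $\cW'\subset\cW$ be a subspace, and for each $\sigma$ let $\cE_\sigma$ be a basis of $\cW'$, with $\cE_{\bar\sigma}=\cE_\sigma$. Then
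$$\sum_\sigma\sum_{w\in\cE_\sigma}o_\sigma(w)\le0.$$
\end{Lemma}

\begin{proof}
We may assume that $r=\dim\cW'\geq1$. Choose a basis of $\cW'$ consisting of sequences in $\cO$, and let $x_t\in\cO^r$ be the vector of their $t$-th entries. By linear independence, no fixed proper subspace of $K^r$ contains $x_t$ for most $t$. There is $C>0$ such that all conjugates of the coordinates of $x_t$ have modulus at most $e^{C\ell_t}$, for most $t$. The elements of $\cE_\sigma$ are the sequences $(f_{\sigma,i}(x_t))_t$ for certain independent linear forms $f_{\sigma,i}$.

If the sum were positive, there would be $\gamma>0$ with
$$\prod_\sigma\prod_i|\sigma(f_{\sigma,i}(x_t))|\le e^{-\gamma\ell_t}\qquad\text{for most }t.$$
For $r=1$ this contradicts $|\Nm x_t|\ge1$. For $r\ge2$, Theorem~\ref{schmidt} with $\epsilon=\gamma/C$ places most $x_t$ in a finite union of proper subspaces. Then one of these subspaces contains most $x_t$, which is again a contradiction.
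\end{proof}

Apply the lemma to the line spanned by $\zeta_i-\zeta_j$. Since $\sum_\sigma\min(\lambda_\sigma(p_i),\lambda_\sigma(p_j))=-\|p_i-p_j\|$, the bound \eqref{differences} gives
\begin{equation}\label{separated}
\|p_i-p_j\|\ge1/D\qquad(i\ne j).
\end{equation}
Next we apply it to the whole space.

\begin{Lemma}\label{upper}
We have $\dim\cW\lesssim M$.
\end{Lemma}

\begin{proof}
Let $r=\dim\cW$, and choose a set $I$ of $r+1$ indices for which the $\zeta_i$ are affinely independent. Let $i_\sigma\in I$ be the first index maximizing $\lambda_\sigma(p_i)$, and take $\cE_\sigma=\{\zeta_i-\zeta_{i_\sigma}:i\in I,\ i\ne i_\sigma\}$. By Lemma~\ref{bases}, \eqref{differences} and $\sum_\sigma\lambda_\sigma=0$,
$$0\ge\sum_\sigma\sum_{i\in I\setminus\{i_\sigma\}}\big(\lambda_\sigma(p_i)+\epsilon_\sigma\big)=\frac rD-\sum_\sigma\lambda_\sigma(p_{i_\sigma}).$$
The last sum is $O(M)$.
\end{proof}

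In the other direction, differences taken in different parts of the square are close to being linearly independent. Call a square \textbf{crowded} if it contains at least two of the points $p_i$.

\begin{Lemma}\label{lower}
For every $R>0$, the number of crowded squares of the form $R(q+[0,1)^2)$ with $q\in\Z^2$ is $\lesssim\dim\cW$.
\end{Lemma}

\begin{proof}
Let $Z_0$ be the set of these $q$. For $q\in Z_0$ choose distinct $p_i,p_j$ in the corresponding square, and put $w_q=\zeta_i-\zeta_j\ne0$. By \eqref{differences},
$$o_\sigma(w_q)\ge R(\lambda_\sigma(q)-C_0),\qquad\text{where }C_0=\max_\sigma\max_{v\in[0,1]^2}|\lambda_\sigma(v)|.$$
For $Z\subset Z_0$ let $r(Z)$ be the dimension of the span of $\{w_q:q\in Z\}$. Suppose that $I,I'\subset Z$ both index bases of this span, and set $z=\sum_{q\in I'}q-\sum_{q\in I}q$. In Lemma~\ref{bases}, use the basis indexed by $I'$ when $\lambda_\sigma(z)>0$, and the one indexed by $I$ otherwise. After dividing by $R$ and using $\sum_\sigma\lambda_\sigma=0$, we get
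\begin{equation}\label{centroid}
\|z\|\le DC_0\,r(Z).
\end{equation}

For $j\in\Z$, let $Z_{\le j}$ and $Z_{>j}$ be the parts of $Z$ with first coordinate $\le j$ and $>j$. Choose $I$ greedily from left to right, and $I'$ greedily from right to left. Then $|I\cap Z_{\le j}|=r(Z_{\le j})$ and $|I'\cap Z_{>j}|=r(Z_{>j})$ for all $j$. The first coordinate of $z$ equals $\sum_j(|I'\cap Z_{>j}|-|I\cap Z_{>j}|)$, so \eqref{centroid} yields
\begin{equation}\label{cuts}
\sum_{j\in\Z}\big(r(Z_{\le j})+r(Z_{>j})-r(Z)\big)\lesssim r(Z).
\end{equation}
Every term of this sum is nonnegative.

Suppose that $Z$ lies in $b\ge2$ consecutive columns of $\Z^2$. At least $b/4$ values of $j$ leave at most $3b/4$ of these columns on each side. By \eqref{cuts}, one of them satisfies
$$r(Z_{\le j})+r(Z_{>j})\le(1+C/b)\,r(Z),$$
where $C$ depends only on $K,u_1,u_2$. Let $\gamma(b)$ be the least constant such that
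$$\sum_{\text{columns }\mathcal C}r(Z\cap\mathcal C)\le\gamma(b)\,r(Z)$$
for all $Z\subset Z_0$ lying in $b$ consecutive columns. Then $\gamma(1)\le1$, and we have shown that $\gamma(b)\le(1+C/b)\gamma(\lfloor3b/4\rfloor)$. The widths in this recursion decrease geometrically, so $\gamma(b)\le e^{2C}$ for all $b$.

The same argument applies to rows. Split $Z_0$ into columns, and then split each column into rows. This gives
\[|Z_0|=\sum_{q\in Z_0}r(\{q\})\le e^{4C}r(Z_0)\le e^{4C}\dim\cW.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{count}]
Consider the half-open dyadic squares of side at most $2M$. One of them contains all the $p_i$. By \eqref{separated}, crowded squares occur at only $O(\log M)$ scales. By Lemmas~\ref{upper} and~\ref{lower}, there are $O(M)$ of them at each scale. Each $p_i$ lies in a smallest crowded square, and is alone in one of its four quarters. Hence $n$ is at most four times the number of crowded squares, and $n\lesssim M\log M$.
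\end{proof}

\subsection{Avoiding the Returns}

\begin{Proposition}\label{times}
Given positive integers $k$ and $J$, there are $\ell_1,C_1>0$ with the following property. Let $\cX$ be a union of at most $J$ cosets of $\fa$ in $K\setminus\{0\}$, and suppose that $s(\zeta)\le\Theta$ on $\cX$, where $\Theta\ge1$. Then there are $v_1,\dots,v_k\in\Z^2\cap[0,C_1\Theta]^2$ such that
$$v_i-v_j\notin H_\zeta\qquad\text{whenever }i<j,\ \zeta\in\cX\text{ and }s(\zeta)>\ell_1.$$
\end{Proposition}

\begin{proof}
Let $a$ be a large power of $2$, to be chosen in terms of $k$ and $J$, and put $b_t=a^{2t}$. Choose $t_0\geq0$ such that $b_{t_0}/a^3\ge\ell_0(2M)$ for all powers of two $M\le a^3$. Call closed squares $Q_1,\dots,Q_k$ of side $b_t$ with integer vertices \emph{good at level $t$} if, for $i<j$, the square $Q_i-Q_j$ meets no $H_\zeta$ with $\zeta\in\cX$ and $s(\zeta)>b_t/a$. For the least $t\ge t_0$ with $b_t/a\ge\Theta$, the squares $Q_i=[0,b_t]^2$ are good, and $b_t\le\max(b_{t_0},a^3\Theta)$.

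Suppose that we have good squares at a level $t>t_0$. Cut each $Q_i$ into $a^4$ squares of side $b_{t-1}$, and choose one of them, $Q_i'$, uniformly and independently. The new squares can fail to be good at level $t-1$ only because of some $\zeta$ with
$$b_t/M<s(\zeta)\le2b_t/M,\qquad M\in\{2a,4a,\dots,a^3\}.$$
Fix $M$ and $i<j$. The square $Q_i-Q_j$ has side $2M\cdot(b_t/M)$, so by Proposition~\ref{count} it meets $H_\zeta$ for $O(JM\log M)$ such $\zeta$. Each of these sets has diameter $O(b_t/M)$. Given $Q_j'$, it therefore meets $Q_i'-Q_j'$ for $O((1+a^2/M)^2)$ of the $a^4$ choices of $Q_i'$. The total probability of failure is thus
$$\lesssim k^2J\sum_M M\log M\,\big(a^{-4}+M^{-2}\big)\lesssim k^2J\,\frac{\log a}a.$$
Choose $a$ so that this probability is less than $1$. Then we can descend to level $t_0$. Take $v_i$ to be a vertex of the final square $Q_i$, and $\ell_1=b_{t_0}/a$.
\end{proof}

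\section{Proof of Theorem~\ref{main}}\label{proof}

We keep the notation of Section~\ref{measures}, and assume that the $\psi_N$ are joint $o(1/\log N)$-quasimodes.

\begin{Lemma}\label{no mass}
For every thin set $S\subset Y$ we have $\mu(\pi^{-1}S\cap\pi'^{-1}S)=0$.
\end{Lemma}

\begin{proof}
Fix $k\ge2$ and a large $R_0$. Let $\cX_N$ be the union of the cosets $mc/N+\fa$ over the nonzero $m\in\cO\cap4\cB(R_0)$. The number of these $m$ does not depend on $N$. For large $N$ none of the cosets contains $0$, because $mc/N$ is nonzero and tends to $0$. Since $\cX_N\subset N^{-1}\fa$, we have $s(\zeta)\le D\log N+O(1)$ on $\cX_N$. Proposition~\ref{times} provides times $v_{1,N},\dots,v_{k,N}$ of size $O_{k,R_0}(\log N)$, with $\ell_1$ independent of $N$. For $i<j$ put
$$y_{ij,N}=u^{v_{i,N}-v_{j,N}}\,\frac cN\in Y,\qquad y_{ij}=\lim_\cU y_{ij,N}.$$

We claim that $y_{ij}$ satisfies \eqref{admissible}. Let $\delta=e^{-\ell_1-1}$, and suppose that $my_{ij,N}\in2\cB(\delta)$ in $Y$ for one of the above $m$. Then some $\zeta\in\cX_N$ has $u^{v_{i,N}-v_{j,N}}\zeta\in2\cB(\delta)$ in $K_\R$. This implies that $v_{i,N}-v_{j,N}\in H_\zeta$ and $s(\zeta)\ge\log(1/\delta)>\ell_1$, contrary to the choice of the times. Since $2\cB(\delta)$ is a neighborhood of $\cB(0)$, the claim follows on passing to the limit.

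Let $\tau_i$ be the representation \eqref{tau} defined by the sequence $g^{v_{i,N}}$, and let $E_i$ be its projection-valued measure. By \eqref{iota},
$$\frac1N\,\omega\big(\iota(n)g^{v_{i,N}},\iota'(m)g^{v_{j,N}}\big)\equiv\Tr(nm\,y_{ij,N})\pmod1$$
for $n,m\in\cO$. It follows from \eqref{weyl} that $\beta=\tau_i\circ\iota$ and $\beta'=\tau_j\circ\iota'$ satisfy \eqref{commutation} with $y=y_{ij}$. Their projection-valued measures are $\pi_*E_i$ and $\pi'_*E_j$. Put $\Pi_i=E_i(\pi^{-1}S\cap\pi'^{-1}S)$. Then Lemma~\ref{orthogonality} gives
$$\|\Pi_j\Pi_i\|\le\|E_j(\pi'^{-1}S)E_i(\pi^{-1}S)\|\le C_SR_0^{-1/8}\qquad(i<j),$$
with $C_S$ independent of $k$ and $R_0$.

Let $\eta=\mu(\pi^{-1}S\cap\pi'^{-1}S)$. By Lemma~\ref{same measure}, $\langle\Pi_i\psi,\psi\rangle=\eta$ for every $i$. Hence
$$k^2\eta^2\le\Big\|\sum_{i=1}^k\Pi_i\psi\Big\|^2\le k+k^2C_SR_0^{-1/8}.$$
Divide by $k^2$, and let $k$ and $R_0$ tend to infinity. We get $\eta=0$.
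\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $g=g^{v_0}$. Suppose that the $\Lambda'$-ergodic components of $\mu$ whose projections to $\widehat L$ have entropy zero under $g$ carry positive mass. Their normalized average is a $\Lambda'$-invariant probability measure $\mu'\ll\mu$, and its projection to $\widehat L$ also has entropy zero. The factors $\pi_*\mu'$ and $\pi'_*\mu'$ are then $\alpha$-invariant and of entropy zero. Apply Lemma~\ref{thin} to each of them, and let $S$ be the union of the two thin sets obtained. Then $\mu'(\pi^{-1}S\cap\pi'^{-1}S)>1/2$, which contradicts Lemma~\ref{no mass}.
\end{proof}

To deduce equidistribution we use the following case of \cite[Theorem 1.3]{EL}.

\begin{Theorem}[Einsiedler--Lindenstrauss]\label{rigidity}
Let $\Z^h$, $h\ge2$, act by automorphisms on a torus $X$, with no virtually cyclic factors, and let $\nu$ be an invariant ergodic probability measure. Then there are a subgroup $\Gamma<\Z^h$ of finite index and a decomposition $\nu=\frac1J(\nu_1+\dots+\nu_J)$ into $\Gamma$-invariant ergodic probability measures with the following property. Each $\nu_j$ is invariant under translation by a closed $\Gamma$-invariant subgroup $G_j\subset X$, and its projection to $X/G_j$ has entropy zero under every element of $\Gamma$.
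\end{Theorem}

\begin{proof}[Proof of Theorem~\ref{reducible}(1) and Corollary~\ref{QUE}]
The decomposition of $\mu$ into $\Lambda'$-ergodic components is obtained by splitting each $\Lambda$-ergodic component into finitely many pieces. There are only countably many pairs $(\Lambda',L)$ as in Theorem~\ref{main}. So almost every $\Lambda$-ergodic component $\nu$ has the following property: for every such pair, every $\Lambda'$-ergodic piece of $\nu$ has positive entropy on $\widehat L$ under some element of $\Lambda'$.

By Definition~\ref{higher rank}, Theorem~\ref{rigidity} applies to $\nu$ and the action generated by $A_1,\dots,A_h$. Let $\Lambda'$ be the image of $\Gamma$, and let $L_j\subset\Z^{2d}$ be the annihilator of $G_j$. Then $L_j$ is $\Lambda'$-invariant and $\widehat{L_j}=\T^{2d}/G_j$. Since $\nu_j$ has entropy zero on this factor, $L_j$ must be isotropic, and so $L_j\otimes\Q\in\mathcal V$. Invariance under $G_j$ means that the Fourier transform of $\nu_j$ is supported in $L_j$. This proves Theorem~\ref{reducible}(1).

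If $\mathcal V$ contains only the zero subspace, each $\nu_j$ is Lebesgue measure. So every semiclassical measure is Lebesgue measure, and the first assertion of Corollary~\ref{QUE} follows by compactness. For the second, note that $B$ lies in the field $\Q[A]$, so that $\Lambda=\langle A,B\rangle$ is diagonalizable. A subgroup of finite index has rank two and contains a positive power of $A$. Its only nonzero invariant subspace is therefore $\Q^{2d}$, and the first assertion applies.
\end{proof}

\section{Isotropic Subspaces and Wider Quasimodes}

It remains to construct the sequences that do not equidistribute. In this section the operators $U_i=U_N(A_i)$ commute. Both constructions rest on the following observation.

\begin{Lemma}\label{overlap}
Let $L\subset\Z^{2d}$ be a subgroup, with annihilator $L^\perp\subset\T^{2d}$. Let $\phi_N,\psi_N$ be unit vectors with $|\langle\psi_N,\phi_N\rangle|^2\ge\eta$, and suppose that $\|T_N(n)\phi_N-\phi_N\|\to0$ for every $n\in L$. Then every semiclassical measure $\mu$ of the $\psi_N$ has $\mu(L^\perp)\ge\eta$.
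\end{Lemma}

\begin{proof}
Use Section~\ref{limit} with $g_N=I$. The vector $\phi=(\phi_N)$ is fixed by $\tau(L)$, so it lies in the range of $E(L^\perp)$. Hence $\mu(L^\perp)=\|E(L^\perp)\psi\|^2\ge|\langle\psi,\phi\rangle|^2\ge\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reducible}(2)]
Take a nonzero $V\in\mathcal V$, and $j\ge1$ such that every $A_i^j$ preserves $V$. Put $L=V\cap2\Z^{2d}$. By \eqref{weyl}, $T_N$ restricts to a representation of $L$. This representation is trivial on $L\cap N\Z^{2d}$, since $n_1\cdot n_2\in2N\Z$ there, and its character vanishes elsewhere. So it is a multiple of the regular representation of a finite quotient of $L$, and has nonzero fixed vectors.

By \eqref{egorov} the fixed space is preserved by the $U_i^j$, and so it contains a unit joint eigenvector $\phi_N$ of these operators. This vector is an orthogonal sum of at most $j^h$ joint eigenvectors of the $U_i$. Let $\psi_N$ be the largest summand, normalized. By Lemma~\ref{overlap}, every semiclassical measure of the $\psi_N$ gives mass at least $j^{-h}$ to the Lebesgue null set $L^\perp$.
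\end{proof}

\begin{proof}[Proof of Proposition~\ref{sharp}]
Let $\chi\in\cH_N$ be the unit vector proportional to $\prod_{i=1}^d\max(1-|y_i|/\sqrt N,0)$, where $|y_i|\le N/2$. Then
$$\|T_N(n)\chi-\chi\|\lesssim|n|N^{-1/2}+|n|^2N^{-1}.$$
For $v\in\Z^h$ write $A^v=\prod A_i^{v_i}$ and $U^v=\prod U_i^{v_i}$. Let $l=\lfloor\delta\log N\rfloor$, with $\delta>0$ so small that $\|A^v\|\le N^{1/4}$ whenever all $|v_i|\le l$. For $\theta\in\T^h$ put
$$\phi_\theta=\sum_{v\in\Z^h}w(v)e(-\theta\cdot v)U^v\chi,\qquad w(v)=\prod_{i=1}^h\max(1-|v_i|/l,0).$$
By \eqref{egorov}, for each fixed $n$ we have $\|T_N(n)\phi_\theta-\phi_\theta\|\lesssim_nl^hN^{-1/4}\to0$, uniformly in $\theta$.

Let $\Delta_\theta=\sum_i\|(U_i-e(\theta_i))\phi_\theta\|^2$. Parseval's identity gives, for a constant $C$ depending only on $h$,
$$\int\|\phi_\theta\|^2d\theta=\sum_vw(v)^2,\qquad\int\Delta_\theta\,d\theta\le\frac C{l^2}\sum_vw(v)^2.$$
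Hence some $\theta$ satisfies $\|\phi_\theta\|^2-l^2\Delta_\theta/(2C)\ge1/2$. For this $\theta$, the unit vector $\phi_N=\phi_\theta/\|\phi_\theta\|$ is a joint $O(1/\log N)$-quasimode, and $\|T_N(n)\phi_N-\phi_N\|\to0$ for every $n$.

By Chebyshev's inequality, at least half of the joint spectral measure of $\phi_N$ for $U_1,\dots,U_h$ lies in a ball of radius $O(1/\log N)$. Divide this ball into $O_\epsilon(1)$ cells of diameter at most $\epsilon/\log N$. Let $\psi_N$ be the normalized spectral projection of $\phi_N$ to the heaviest cell. Then $\psi_N$ is a joint $(\epsilon/\log N)$-quasimode, and $|\langle\psi_N,\phi_N\rangle|^2\gtrsim_\epsilon1$. Lemma~\ref{overlap} with $L=\Z^{2d}$ gives an atom at the origin.
\end{proof}

\end{document}
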